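# Almost periodic patches for the generalized SQG equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\alpha\in(0,1)$ the generalized surface quasi-geostrophic equation has patch solutions with analytic boundary, arbitrarily close to the Rankine vortex, which are almost periodic in time and fill infinite-dimensional invariant tori. No value of $\alpha$ is excluded and no external parameter is used. We also obtain positive measure families of quasi-periodic patches with any number of frequencies. The tori are built by adding one short wave at a time, in a Lagrangian parametrization of the boundary. The main ingredients are an analytic Egorov theorem with no smallness assumption, and an asymptotic formula for the twist of a short wave riding on a quasi-periodic patch.

## 1. Introduction

We study the equations
$$
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\qquad x\in\mathbb R^2. \tag{1.1}
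$$
They connect the Euler equations ($\alpha=0$) with the surface quasi-geostrophic equation ($\alpha=1$). A patch is a solution of the form $\theta=\mathbf 1_{D(t)}$. We work in the range $0<\alpha<1$, where the velocity of a patch is bounded but not Lipschitz.

Regular patches exist locally in time [Ga, KYZ]. Simulations suggest that they can become singular [CFMR], and this has been proved for small $\alpha$ on the half-plane [KRYZ] and for touching patches [JZ]. No general theory provides global regular patches, so they have to be constructed.

### 1.1. Periodic patches

The disc, or Rankine vortex, is stationary. Burbea [Bu] found rotating Euler patches bifurcating from it. The corresponding result for (1.1) is due to Hassainia and Hmidi [HH] for $\alpha<1$, and to Castro, Córdoba and Gómez-Serrano [CCG] for $\alpha\ge1$. These motions have one frequency and involve no small divisors.

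### 1.2. Quasi-periodic and almost periodic solutions

Hassainia, Hmidi and Masmoudi [HHM] constructed quasi-periodic patches near the disc when $\alpha$ lies in a Cantor subset of $(0,\frac12)$ of nearly full measure. There the exponent is the parameter that removes resonances. Gómez-Serrano, Ionescu and Park [GIP] treated $\alpha\in(1,2)$, with the amplitudes as parameters. Related results cover Euler patches near Kirchhoff ellipses [BHM] and the shallow-water model [HR].

All these theorems fix the number of frequencies first, and the admissible amplitude shrinks as that number grows. Yet a typical solution of the equation linearized at the disc has infinitely many frequencies. It is natural to ask whether such motions exist for the nonlinear equation.

For non-integrable PDEs, infinite-dimensional KAM tori were first found with the help of infinitely many external parameters [Pö, Bo]. Bernier, Grébert and Robert [BGR] removed these parameters for NLS on the circle. Later work includes [BP] on NLS, [WY] on perturbations of mKdV, and [Hu] on generalized Benjamin–Ono equations. Almost periodic solutions are also known for a forced quasi-linear Airy equation [CMP], and for the Euler equations on tori by an explicit construction [FM]. We know of no such result for (1.1) with $\alpha>0$. In this case the contour equation is quasi-linear and its dispersion has order $\alpha<1$.

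### 1.3. Main result and ideas of the proof

We rescale time so that the contour equation takes the form (2.1) below. Let $\mathbb Z^{(\mathbb N)}$ be the group of finitely supported integer sequences. Given positive integers $\mathbf j=(j_n)$, put $|l|=\sum j_n|l_n|$.

**Theorem 1.1.** *Let $\alpha\in(0,1)$, $s>0$, $\epsilon\in(0,\frac12)$, and let $\mathbb J$ be an infinite set of positive integers. There exist $j_1<j_2<\dots$ in $\mathbb J$, rationally independent numbers $\nu_n\in(0,j_n)$, a real number $c$, and real coefficients $Z_l$ with*
$$
\sum_{l\in\mathbb Z^{(\mathbb N)}}(1+|l|)e^{s|l|}\,|Z_l-\delta_{l,0}|\le\epsilon,
$$
*such that the following holds.*

1. *For every $\varphi\in\mathbb T^{\mathbb N}$, the analytic curves*
$$
z_\varphi(t,\sigma)=e^{\mathrm i(\sigma+ct)}\sum_l Z_l\,e^{\mathrm il\cdot(\varphi+\nu t+\mathbf j\sigma)},\qquad \sigma\in\mathbb T,
$$
*bound a patch solution $D_\varphi(t)$ of (1.1), defined for all $t\in\mathbb R$.*
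2. *The map $\varphi\mapsto\partial D_\varphi(0)$ is a homeomorphism onto its image for the Hausdorff distance, and $D_\varphi(t)=D_{\varphi+(\nu-c\mathbf j)t}(0)$.*
3. *In every uniformly rotating frame, the closure of each orbit is homeomorphic to $\mathbb T^{\mathbb N}$, and the motion on it is conjugate to a linear flow with rationally independent frequencies. In particular, these patches are almost periodic and are not quasi-periodic.*

The construction passes through finite-dimensional tori.

**Theorem 1.2.** *Under the same assumptions, for every $d\ge1$ there are $j_1<\dots<j_d$ in $\mathbb J$ and a set of Diophantine vectors $\nu\in\mathbb R^d$ of positive measure, each of which carries a solution as above, satisfying 1 and 2 with $\mathbb T^d$ in place of $\mathbb T^{\mathbb N}$.*

**Remarks.**

1. The equation is fixed. Even in finite dimension, Theorem 1.2 reaches the exponents $\alpha\in[\frac12,1)$ and the exceptional exponents of $(0,\frac12)$, which are left out in [HHM]. On the other hand, our wave numbers $j_n$ must be large and sparse, while those of [HHM] are arbitrary.
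2. Taking for $\mathbb J$ the multiples of an integer gives patches with the corresponding rotational symmetry.
3. We do not obtain tori of full dimension or their linear stability, and we do not treat $\alpha\ge1$.

As in [Pö, BGR], we pass from a torus of dimension $d$ to a nearby torus of dimension $d+1$. There are four steps.

① *Lagrangian reformulation (Section 2).* We look for traveling waves, as in [BFM], but parametrize the boundary by fluid particles. The linearized equation then has no transport term. It is triangular up to errors that vanish at a solution, in the spirit of [BB].

② *Egorov theorem (Section 3).* Following [BM, HHM], a pseudo-differential flow removes the variable coefficients of nonnegative order. Here the generator is not small. We show that the Lie series nevertheless converges in analytic norms, because $\alpha<1$. Lie series of analytic symbols with small generators were used in [BGP].

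③ *Non-degeneracy (Section 4).* We add a wave of large wave number $j$ and amplitude $\varepsilon$. By a modulation argument in the style of Whitham [Wh], its frequency shift is asymptotic to
$$
\Big(\alpha-\frac{2^\alpha}{1+\alpha}\Big)j^{2+\alpha}\varepsilon^2
$$
times a positive average over the old torus. The first factor is negative on $(0,1)$. Hence the new amplitude moves the new frequency, whatever the old torus is.

④ *Nash–Moser scheme (Section 5).* The new wave may create finitely many exact resonances between normal frequencies. We absorb them in matrix blocks by the device of [MP, El], and then run a Newton iteration.

## 2. Lagrangian reformulation

### 2.1. Contour dynamics equation

The symbol $\int_{\mathbb T}$ denotes the average over $\mathbb T=\mathbb R/2\pi\mathbb Z$. Positively oriented simple curves $z(t,\cdot)$ bound a patch solution as soon as
$$
e(z):=\partial_tz(t,\sigma)-\int_{\mathbb T}\frac{\partial_\sigma z(t,\sigma')}{|z(t,\sigma)-z(t,\sigma')|^\alpha}\,d\sigma'=0. \tag{2.1}
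$$
The integral is the velocity $u=-\nabla^\perp\psi$, where $\psi(x)=\frac1{2\pi}\int_D|x-x'|^{-\alpha}dx'$ is of class $C^1$.

Fix $d\ge0$ and $\mathbf j\in(\mathbb N^*)^d$. For $f$ on $\mathbb T^d$, let $\langle f\rangle$ be its average and $f^\vee(\varphi)=f(-\varphi)$. Let $f^{\rm ev}$ and $f^{\rm od}$ be its even and odd parts. We call $f$ *real* if its Fourier coefficients are real. In that case $f^\vee=\bar f$, $f^{\rm ev}=\operatorname{Re}f$ and $f^{\rm od}=\mathrm i\operatorname{Im}f$. Put $D_\nu=-\mathrm i\nu\cdot\partial_\varphi$ and $\Lambda=1+D_{\mathbf j}$.

We look for
$$
z(t,\sigma)=e^{\mathrm i(\sigma+ct)}Z(\nu t+\mathbf j\sigma)
$$
with $Z$ real. Set
$$
P=\Lambda Z,\qquad J=\frac1{PP^\vee},\qquad a=J^{\alpha/2},
$$
$$
q_Z(\varphi,\eta)=\frac{e^{\mathrm i\eta}Z(\varphi+\mathbf j\eta)-Z(\varphi)}{e^{\mathrm i\eta}-1},\qquad g=(q_Zq_Z^\vee)^{-\alpha/2}.
$$
For kernels, the reflection acts on $(\varphi,\eta)$. At $\eta=0$ we have $q_Z=P$ and $g=a$. Then $e(z)=\mathrm ie^{\mathrm i(\sigma+ct)}F$, where
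$$
F=(c+D_\nu)Z-\mathcal N(Z),\qquad \mathcal N(Z)=\int_{\mathbb T}\frac{g(\varphi,\eta)}{|1-e^{\mathrm i\eta}|^{\alpha}}\,e^{\mathrm i\eta}P(\varphi+\mathbf j\eta)\,d\eta .
$$
We fix the scale of the patch by requiring $\langle a\rangle=1$, and we write
$$
\mathcal F=(F,\langle a\rangle-1).
$$
The differential $d\mathcal F$ is always taken in $(Z,c)$, with $\nu$ fixed.

### 2.2. Function spaces

Let $X_s$ be the Banach algebra with norm $\|f\|_s=\sum|f_l|e^{s|l|}$. Put
$$
\|f\|_s'=\sum(1+|l|)|f_l|e^{s|l|},\qquad \mathcal X_s=\bigcap_{s'<s}X_{s'}.
$$
Kernels $\sum g_{l,n}e^{\mathrm il\cdot\varphi}e^{\mathrm in\eta}$ form a Banach algebra for the weight $e^{s\max(|l|,|n|)}$. Summing a geometric series gives $\|q_Z-1\|_s\le\|Z-1\|'_s$.

We always assume $\|Z-1\|'_s<\frac12$. Then the curve is simple. Moreover, $g$ and $\mathcal F$ are holomorphic functions of $Z$, with locally bounded derivatives from $\|\cdot\|'_s$ to $\|\cdot\|_s$. We use this holomorphic extension for complex $Z,c,\nu$.

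We recall from [HH, HHM] that
$$
\mathsf k(n):=\int_{\mathbb T}\frac{e^{\mathrm in\eta}\,d\eta}{|1-e^{\mathrm i\eta}|^\alpha}=\kappa\,\frac{\Gamma(|n|+\frac\alpha2)}{\Gamma(|n|+1-\frac\alpha2)},\qquad \kappa=\frac1{2\pi}\int_{\mathbb R}\frac{\cos x}{|x|^\alpha}\,dx>0 .
$$
By Stirling's formula, $\mathsf k$ extends holomorphically to a sector around the positive half-line, where $\mathsf k(\xi)=\kappa\xi^{\alpha-1}(1+O(\xi^{-2}))$.

### 2.3. Linearized operator

Let $K(\varphi)$ be the operator on functions of $\sigma$ with kernel $|z(\sigma)-z(\sigma')|^{-\alpha}$, where $z(\sigma)=e^{\mathrm i\sigma}Z(\varphi+\mathbf j\sigma)$. Put
$$
L=D_\nu-DK,\qquad D=-\mathrm i\partial_\sigma .
$$
We say that $e^{\mathrm iq\sigma}f(\varphi+\mathbf j\sigma)$ has *momentum* $q$, and identify it with $f$. On such functions $D=q+D_{\mathbf j}$, and $K$ acts by
$$
K^{[q]}f=\int_{\mathbb T}|1-e^{\mathrm i\eta}|^{-\alpha}g(\varphi,\eta)\,e^{\mathrm iq\eta}f(\varphi+\mathbf j\eta)\,d\eta .
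$$
The restriction of $L$ is denoted by $L^{[q]}$. Unless stated otherwise, $q=0$. In that case $L$ exchanges even and odd functions.

**Lemma 2.1.** *Write $H=P(J\rho+\beta)$ with $\rho$ even and $\beta$ odd, and put $G\rho=(dF[PJ\rho]/P)^{\rm ev}$. Then, in $X_s$,*
$$
dF[H]=P\big(JL\rho+G\rho+D_\nu\beta\big)+O(\|F\|'_s\|H\|_s). \tag{2.2}
$$
*Moreover, if $\vartheta$ is one of the angles and $D_\vartheta=-\mathrm i\partial_\vartheta$, then $L(P^\vee D_\vartheta Z)^{\rm od}$ is linear in $F$, $F^\vee$ and their first derivatives, with coefficients holomorphic in $Z$.*

*Proof.* By holomorphy we may assume that the data are real. Write $v\wedge w=\operatorname{Im}(\bar vw)$. For any variation $h$ of $z$, put $\rho=h\wedge z_\sigma$.

We have $e\wedge z_\sigma=z_t\wedge z_\sigma-\partial_\sigma\psi(z)$. The variation of $z_t\wedge z_\sigma$ is $\rho_t+\partial_\sigma(z_t\wedge h)$. The variation of $\psi(z)$ is $\nabla\psi\cdot h+K\rho=u\wedge h+K\rho$. Hence
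$$
de[h]\wedge z_\sigma=\rho_t-\partial_\sigma K\rho+e_\sigma\wedge h. \tag{2.3}
$$
For $h=e^{\mathrm i(\sigma+ct)}H$, this reads
$$
(dF[H]/P)^{\rm od}=JL\rho+J\big(H(\Lambda F)^\vee\big)^{\rm od}.
$$
Invariance under reparametrization gives $dF[P\beta]=PD_\nu\beta+\beta\Lambda F$. These two identities prove (2.2).

For the last claim, apply (2.3) to $h=\partial_\vartheta z$. Then $de[h]=\partial_\vartheta e$ and $\rho=\mathrm i(P^\vee D_\vartheta Z)^{\rm od}$. ∎

## 3. An analytic Egorov theorem

Put
$$
i_0=\Big\lfloor\frac1{1-\alpha}\Big\rfloor,\qquad \delta=(i_0+1)(1-\alpha)-1\in(0,1-\alpha],\qquad \alpha'=\max(2\alpha-1,0),
$$
and $h_i(\xi)=\xi|\xi|^{-i(1-\alpha)}$, with $h_i(0)=0$. For integers $n,n'$ and $2\le i\le i_0$,
$$
|h_1(n)-h_1(n')|\le2|n-n'|^\alpha,\qquad |h_i(n)-h_i(n')|\le2|n-n'|^{\alpha'}. \tag{3.1}
$$
Operators in $\sigma$ depending on $\varphi$ are written as matrices $\sum_lX_{nn'}(l)e^{\mathrm il\cdot\varphi}$ in the basis $(e^{\mathrm in\sigma})$. Let $\mathcal A_s$ be the Banach algebra with norm
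$$
\|X\|_s=\sum_le^{s|l|}\sup_{n'}\,\langle n'\rangle^\delta\sum_n|X_{nn'}(l)| .
$$
Given odd functions $b_1,\dots,b_{i_0}$, set
$$
B=\sum_ib_i(\varphi+\mathbf j\sigma)h_i(D),\qquad U=e^B .
$$

**Proposition 3.1.** *There are even functions $\Pi_i$ and a momentum preserving operator $R$ such that*
$$
U^{-1}LU=D_\nu-\sum_{i=1}^{i_0}(\Pi_i-D_\nu b_i)\,h_i(D)-R . \tag{3.2}
$$
*Here $\Pi_1=\kappa a$, and $\Pi_i$ is a real polynomial in $a,b_1,\dots,b_{i-1}$ and their derivatives along $\mathbf j$ and $\nu$. Moreover:*

1. *$R$ is holomorphic in $(Z,b,\nu)$, and has real entries when these data are real. For $b$ in a bounded set of $X_s^{i_0}$, bounded $\nu$ and small $\mathfrak d>0$,*
$$
\|R\|_{s-\mathfrak d}+\|U^{\pm1}\|_{X_s\to X_{s-\mathfrak d}}\le\exp\big(C\mathfrak d^{-1/(1-\alpha)}\big).
$$
*The bound for $U^{\pm1}$ holds at each momentum $q$, with $C$ depending on $q$.*
2. *If $b$ is real and $|t|\le1$, then $e^{tB}$ is bounded at momentum $q$ for the norm $\|(\langle D_\varphi\rangle+|q|)^rf\|_{L^2}$, uniformly in $q$, for each $r\ge0$.*

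*Proof.* Let $\mathbf e_l$ be multiplication by $e^{\mathrm il\cdot(\varphi+\mathbf j\sigma)}$. Then
$$
DK=\sum_{l,n}g_{l,n}\,\mathbf e_lf_{l,n}(D),\qquad f_{l,n}(\xi)=(\xi+\mathbf j\cdot l)\,\mathsf k(\xi+n),\qquad \sum_ng_{l,n}=a_l .
$$
We use the Lie series
$$
U^{-1}LU=D_\nu+\sum_{k\ge0}\frac{(-\operatorname{ad}_B)^k(D_\nu B)}{(k+1)!}-\sum_{k\ge0}\frac{(-\operatorname{ad}_B)^k(DK)}{k!}.
$$
After Fourier expansion, the terms of index $k$ are sums of words
$$
\big[\mathbf e_{l_k}h(D),\dots,[\mathbf e_{l_1}h(D),\mathbf e_{l_0}f_0(D)]\dots\big]=\mathbf e_{l_0+\dots+l_k}f_k(D).
$$
Each $h$ is one of the $h_i$, and $f_0$ is either an $h_i$ (we then put $n=0$) or $f_{l_0,n}$. Define the degree of the word by
$$
N=\max(1,|l_0|,|n|)+|l_1|+\dots+|l_k|.
$$
The moduli of the coefficients of the words, weighted by $N^{-1}e^{sN}$, have sum at most $C^{k+1}$.

If $|\xi|\le20N$, expanding the commutators gives $|f_k(\xi)|\le CN(CN^\alpha)^k$.

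If $|\xi|>20N$, we claim that
$$
|f_k(\xi)|\le C|\xi|^\alpha\big(CN|\xi|^{\alpha-1}\big)^k. \tag{3.3}
$$
The symbol after $p$ commutators satisfies
$$
f_p(\zeta)=\big[h(\zeta+\lambda)-h(\zeta)\big]f_{p-1}(\zeta)-h(\zeta)\big[f_{p-1}(\zeta+\mathbf j\cdot l_p)-f_{p-1}(\zeta)\big],
$$
where $\lambda=\mathbf j\cdot(l_0+\dots+l_{p-1})$. Consider the complex discs centered at $\xi$ with radii
$$
\frac{|\xi|}2-\frac{p|\xi|}{4k}-|l_1|-\dots-|l_p|,\qquad 0\le p\le k .
$$
The function $f_0$ is holomorphic and $O(|\xi|^\alpha)$ on the first disc. By Cauchy's inequality, passing from one disc to the next multiplies the supremum by at most $C|\xi|^{\alpha-1}(N+k|l_p|)$. The arithmetic-geometric mean inequality gives $\prod_p(N+k|l_p|)\le(2N)^k$. This proves (3.3).

For $k\ge i_0$, keep $i_0$ of the factors $|\xi|^{\alpha-1}$ in (3.3), and bound the others by $N^{\alpha-1}$. Since $\alpha-i_0(1-\alpha)=-\delta$, both regimes give
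$$
|f_k(\xi)|\le C\langle\xi\rangle^{-\delta}N^{i_0+2}(CN^\alpha)^k .
$$
These words therefore contribute to $\|R\|_{s-\mathfrak d}$ at most
$$
\sum_k\frac{C^{k+1}}{k!}\sup_{N\ge1}N^{\alpha k+i_0+3}e^{-\mathfrak dN}\le\exp\big(C\mathfrak d^{-1/(1-\alpha)}\big).
$$

For $k<i_0$, replace $f_{l_0,n}$ by $\kappa h_1$, and replace each difference by the first term of its Taylor expansion. The error is $O(N^C\langle\xi\rangle^{\alpha-1})$, and we put it in $R$. With this replacement, the commutator of $bh_i$ and $fh_{i'}$ becomes
$$
\big[(1-i(1-\alpha))\,bD_{\mathbf j}f-(1-i'(1-\alpha))\,fD_{\mathbf j}b\big]h_{i+i'} .
$$
The bracket is even when $b$ is odd and $f$ is even. Terms $h_i$ with $i>i_0$ go to $R$, and the others define the $\Pi_i$. Holomorphy follows from uniform convergence.

At fixed momentum, $B$ maps $X_s$ to $X_{s-\mathfrak d}$ with norm $O(\mathfrak d^{-\alpha})$. Hence $\|B^k\|\le C^k(k/\mathfrak d)^{\alpha k}$ for the same total loss of width. This gives the bound on $U^{\pm1}$ and justifies the series above.

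Finally, real odd functions take imaginary values. Since the $h_i$ are real and Lipschitz on $\mathbb Z$, the operator $B+B^*$ is bounded on $L^2$, uniformly in $q$. The same holds for $[\mathsf w,B]\mathsf w^{-1}$ with $\mathsf w=(\langle D_\varphi\rangle+|q|)^r$, because the commutator gains one power of the weight and $\alpha<1$. Gronwall's lemma gives 2. ∎

## 4. Frequencies structure

### 4.1. Good tori

*Reduction data* for $(Z,\nu)$ consist of the following objects.

- Odd functions $b_i$ and numbers $\Omega_i$, with $\Omega_1=\kappa$. We put $\Omega(\xi)=\sum\Omega_ih_i(\xi)$.
- A map $p:\mathbb Z\to\mathbb Z$ that is the identity outside a finite set.
- An invertible matrix $\Phi$, with $\Phi^{\pm1}-1\in\mathcal A_s$, such that $\Phi_{nn'}(l)=0$ unless $n-p(n')=\mathbf j\cdot l$.
- A matrix $A=\Omega(p)+A'$, independent of $\varphi$, with $A'\in\mathcal A_s$. It is block diagonal with respect to the level sets of $p$. The block on $p^{-1}(q)$, possibly empty, is called $A_q$.

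Their *errors* $e_i$ and $Y$ are defined by
$$
e_i=\Pi_i-\Omega_i-D_\nu b_i,\qquad (D_\nu-\Omega(D)-R)\,\Phi=\Phi\,(D_\nu-A-Y).
$$
By (3.1), $\Omega(D)\Phi-\Phi\Omega(p)$ belongs to $\mathcal A_{s'}$ for $s'<s$. Hence so does $Y$. With $V=U\Phi$, identity (3.2) becomes
$$
LV=V(D_\nu-A-Y)-U\Big(\sum_ie_ih_i(D)\Big)\Phi. \tag{4.1}
$$
For large $j$, the block $A_j$ is a scalar $\mu_j=\kappa j^\alpha+O(j^{\alpha'})$. Put
$$
\Sigma_q=\{0\}\cup\operatorname{spec}A_q\cup\bigcup_n\big(\operatorname{spec}A_{n+q}-\operatorname{spec}A_n\big).
$$
Then
$$
\Sigma_q=O(\langle q\rangle^\alpha),\qquad \operatorname{spec}A_{n+q}-\operatorname{spec}A_n=O(\langle q\rangle|n|^{-\delta})\quad\text{for }|n|>2|q|. \tag{4.2}
$$

**Definition 4.1.** A *good torus* of dimension $d$ and width $s$ is a real triple $(Z,c,\nu)$ with the following properties.

- **(G1)** $\|Z-1\|'_s<\frac12$ and $\mathcal F=0$.
- **(G2)** There are reduction data with $b$ and $\Omega$ real, $e_i=0$ and $Y=0$.
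- **(G3)** There are $\gamma,\tau,L_0>0$ such that $|\nu\cdot l|\ge\gamma|l|^{-\tau}$ for $l\ne0$, and
$$
\operatorname{dist}\big(\nu\cdot l+k\mu_j,\ \Sigma_{\mathbf j\cdot l+kj}\big)\ge\gamma(|l|+|k|j)^{-\tau}
$$
whenever $k\in\mathbb Z$, $j\ge L_0$ and $|l|\ge L_0(1+|k|j^{\alpha'})$.
- **(G4)** $d\mathcal F$ has a real linear right inverse that is continuous both on $\mathcal X_s\times\mathbb C$ and on $C^\infty(\mathbb T^d)\times\mathbb C$.

The Rankine vortex $Z=1$, $c=\mathsf k(1)$ is a good torus of dimension $0$ and of any width. Indeed, $DK$ is diagonal, (G3) is empty, and $\mathcal F=(cZ-\mathsf k(1)Z^{1-\alpha},Z^{-\alpha}-1)$.

Under (G2), $\mu_j$ is real for large $j$. To see this, let $\mathbf v_j$ be the $j$-th basis vector. The vector $\Phi\mathbf v_j=\mathbf v_j+O(j^{-\delta})$ is annihilated by $D_\nu-\Omega(D)-R+\mu_j$. Conjugating its coefficients gives a vector annihilated by the same operator with $\bar\mu_j$ in place of $\mu_j$. The functional $f\mapsto(\Phi^{-1}f)_j(0)$ vanishes on the range of the first operator, and equals $1+O(j^{-\delta})$ on the second vector. Thus $\mu_j=\bar\mu_j$.

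Taking real parts of the coefficients of $\Phi\mathbf v_j$, we obtain a real function $w=w_j$ with
$$
(L^{[j]}+\mu_j)w=0,\qquad w=U\big(1+O(j^{-\delta})\big). \tag{4.3}
$$

The theorems follow from the next statement, which is proved in Sections 4 and 5.

**Proposition 4.2.** *Let $(Z,c,\nu)$ be a good torus of dimension $d$ and width $s$, and let $0<s^+<s$. Let $j$ be large enough, and then $\varepsilon_0>0$ small enough. There is a set of positive measure of vectors $\nu^+\in\mathbb R^{d+1}$, each of which is the frequency of a good torus $(Z^+,c^+,\nu^+)$ with wave vector $(\mathbf j,j)$ and width $s^+$. It satisfies*
$$
\|Z^+-Z\|'_{s^+}+|c^+-c|+|\nu^+-(\nu,\mu_j)|=O(\varepsilon_0),
$$
*and $Z^+_l\neq0$ for some $l$ whose last component is $\pm1$.*

### 4.2. Formal solutions

Let $\vartheta$ be the new angle. Put $\mu=\mu_j$ and $\nu^0=(\nu,\mu)$. The *harmonic* $k$ of a function on $\mathbb T^{d+1}$ is its component along $e^{\mathrm ik\vartheta}$. On this harmonic, $L$ acts as $L^{[kj]}+k\mu$.

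**Lemma 4.3.** *For large $j$, the quantities*
$$
|\nu\cdot l+k\mu|\quad\big((l,k)\neq0\big),\qquad \operatorname{dist}\big(\nu\cdot l+k\mu,\operatorname{spec}A_{\mathbf j\cdot l+kj}\big)\quad\big(k\ge1,\ (l,k)\ne(0,1)\big)
$$
*are at least $\gamma_1(|l|+|k|j)^{-\tau}$, with $\gamma_1>0$ independent of $j$.*

*Proof.* By (G3), we may assume $k\neq0$ and $|l|<L_0(1+|k|j^{\alpha'})$. Then $|l|=o(|k|j^\alpha)$ uniformly in $k$, which settles the first quantity. For $k\ge2$, the second is at least $\kappa j^\alpha(k-k^\alpha-o(k))$.

Let $k=1$. Then $\operatorname{spec}A_{\mathbf j\cdot l+j}-\mu\subset\Sigma_{\mathbf j\cdot l}$. For $|l|\ge L_0$, use (G3) with $k=0$. For $0<|l|<L_0$, the distance tends to $|\nu\cdot l|$ as $j\to\infty$, by (4.2). ∎

Define
$$
Z_1=P(J\rho+\beta),\qquad \rho=we^{\mathrm i\vartheta}+w^\vee e^{-\mathrm i\vartheta},\qquad D_{\nu^0}\beta=-G\rho .
$$
By Lemma 2.1, $dF[Z_1]=0$. Moreover,
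$$
\rho_1:=(P^\vee D_\vartheta Z_1)^{\rm od}=we^{\mathrm i\vartheta}-w^\vee e^{-\mathrm i\vartheta}.
$$

The operator
$$
\mathcal D_0(H,\hat c,t)=d\mathcal F[H,\hat c]+t\,(D_\vartheta Z_1,0)
$$
has a real right inverse on $\mathcal X_s(\mathbb T^{d+1})\times\mathbb C$, which we now fix. On the harmonic $0$, use (G4). On the other harmonics, write the right-hand side as $P(Jf_1+f_2)$, with $f_1$ odd and $f_2$ even. By (2.2), we must first solve $L\rho+t\rho_1=f_1$.

For $k\ge1$, the operator $V$ conjugates $L$ to the multiplier $\nu\cdot l+k\mu-A_{\mathbf j\cdot l+kj}$. By Lemma 4.3, its inverse has polynomial growth except at $(l,k)=(0,1)$. The missing direction is $w$, and we choose $t$ to remove it. Negative harmonics are determined by parity. Finally, $\beta$ is found by inverting $D_{\nu^0}$.

**Lemma 4.4.** *Let $y=(\zeta,\varepsilon)\in\mathbb R^d\times\mathbb R$. The equation $\mathcal F=0$ has a real formal power series solution*
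$$
Z(y),\qquad c(y),\qquad \nu(y)=\big(\nu+\zeta,\ \nu_*(y)\big),
$$
*with coefficients in $\mathcal X_s$, equal to $(Z,c,\nu^0)$ at $y=0$, and with $\partial_\varepsilon Z(0)=Z_1$. The coefficient of $\varepsilon^n$ in $Z(y)$ contains only harmonics $|k|\le n$ with $k\equiv n\pmod2$. The series $c$ and $\nu_*$ are even in $\varepsilon$.*

*Proof.* Argue by induction on the total degree. At order $\zeta^{\mathsf a}\varepsilon^n$, the new unknowns are the corresponding coefficients of $Z$ and $c$, and the coefficient of $\zeta^{\mathsf a}\varepsilon^{n-1}$ in $\nu_*$. They enter through $\mathcal D_0$, and all other terms are known. The restriction on harmonics is preserved by products, by reflection and by the right inverse. For even $n$ the harmonics $\pm1$ are absent, so $t=0$. For odd $n$ the harmonic $0$ is absent, so $\hat c=0$. ∎

### 4.3. Non-degeneracy

Let $T$ be the coefficient of $\varepsilon^2$ in $\nu_*$.

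**Proposition 4.5.** *As $j\to\infty$, we have $\nabla_\zeta\nu_*(0)=o(j^\alpha)$ and*
$$
T=\kappa\Big(\alpha-\frac{2^\alpha}{1+\alpha}\Big)\langle aJ^2\rangle\,j^{2+\alpha}+o(j^{2+\alpha}).
$$
*In particular, $T\ne0$ for large $j$.*

The last claim holds because $aJ^2>0$ and $\alpha(1+\alpha)<2\alpha<2^\alpha$ on $(0,1)$.

*Proof.* In this proof, $O$ and $o$ refer to every $C^r$ norm on the real torus. The symbol $o(j^b)$ means $O(j^{b-b'})$ for some $b'>0$. For linear operators on $C^\infty$, these symbols allow a finite loss of derivatives.

**Step 1: the eigenfunction.** We show that
$$
w=e^{\mathrm iS}(1+o(1))
$$
for a real-valued function $S=O(j^\alpha)$.

For any such $S$ and any $f=O(1)$, we have
$$
e^{-\mathrm iS}h_i(j+D_{\mathbf j})(e^{\mathrm iS}f)=h_i(j+\mathbf j\cdot\nabla S)f+O(j^{\alpha-1}). \tag{4.4}
$$
Indeed, expand $h_i(j+x)$ in $x$ to order $n$. The remainder is $O(j^{\alpha-n}|x|^n)$ on the integers. Its contribution is negligible for large $n$, since each derivative of $e^{\mathrm iS}f$ costs only $j^\alpha$. In the polynomial part, $(\mathbf j\cdot\nabla S+D_{\mathbf j})^nf=(\mathbf j\cdot\nabla S)^nf+O(j^{(n-1)\alpha})$.

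By (4.3), $w$ is the value at $t=1$ of the solution of $\partial_tf=Bf$ with datum $1+o(1)$. Consider the equation
$$
\mathrm i\partial_tS=\sum_ib_i\,h_i(j+\mathbf j\cdot\nabla S),\qquad S|_{t=0}=0 .
$$
Each Picard iteration gains a factor $j^{\alpha-1}$. Finitely many of them give a real-valued $S=O(j^\alpha)$ that solves it up to $O(j^{\alpha-1})$.

By (4.4), the equation for $W=e^{-\mathrm iS}f$ is then $\partial_tW=O(j^{\alpha-1})W$. Picard iteration solves it up to any negative power of $j$. Proposition 3.1(2) controls the difference from the exact solution. This proves the claim.

**Step 2: oscillatory integrals.** Put
$$
E=e^{\mathrm i(\vartheta+S)},\qquad \Theta=j\eta+S(\varphi+\mathbf j\eta)-S(\varphi),\qquad \mathsf D_k=\frac{e^{\mathrm ik\Theta}-1}{e^{\mathrm i\eta}-1}.
$$
Translation by $(\mathbf j\eta,j\eta)$ multiplies $E$ by $e^{\mathrm i\Theta}$. Let $f(\varphi,\eta)=O(1)$, let $k_1,\dots,k_r$ be nonzero integers, and assume $(r,k_0)\neq(0,0)$. Then
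$$
\int_{\mathbb T}\frac{f\,e^{\mathrm ik_0\Theta}\,\mathsf D_{k_1}\cdots\mathsf D_{k_r}}{|1-e^{\mathrm i\eta}|^\alpha}\,d\eta
=j^{r+\alpha-1}\bigg(\frac{f|_{\eta=0}}{2\pi}\int_{\mathbb R}\frac{e^{\mathrm ik_0x}}{|x|^\alpha}\prod_{i=1}^r\frac{e^{\mathrm ik_ix}-1}{\mathrm ix}\,dx+o(1)\bigg). \tag{4.5}
$$
For $r=k_0=0$ the integral is $O(1)$.

To prove (4.5), note that $\eta\mapsto\Theta/j$ is a circle diffeomorphism of the form $\mathrm{id}+O(j^{\alpha-1})$. This reduces the formula to the case $S=0$. For $r=0$, expand $f$ in Fourier series in $\eta$ and use the asymptotics of $\mathsf k$. For $r\ge1$, put $x=j\eta$. The integrand is $O(|x|^{-\alpha}\langle x\rangle^{-1})$, and freezing the amplitude at $\eta=0$ costs a factor $|x|/j$.

All the integrals needed below follow from
$$
I(n):=\frac1{2\pi}\int_{\mathbb R}\frac{1-\cos nx}{|x|^{2+\alpha}}\,dx=\frac{\kappa|n|^{1+\alpha}}{\alpha(1+\alpha)},\qquad
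\frac1{2\pi}\int_{\mathbb R}\frac{\sin x}{x|x|^\alpha}\,dx=\frac\kappa\alpha .
$$

**Step 3: ellipticity.** Put $\omega=\mu+\nu\cdot\nabla S$. Formulas (4.3) and (4.5) give $\omega=\kappa aj^\alpha+o(j^\alpha)$. Consequently,
$$
e^{-\mathrm ikS}(D_\nu+k\mu)e^{\mathrm ikS}=k\omega+o(j^\alpha),\qquad
e^{-2\mathrm iS}(L^{[2j]}+2\mu)e^{2\mathrm iS}=(2-2^\alpha)\omega+o(j^\alpha).
$$
For $k=1,2$, a finite Neumann series inverts these operators up to any negative power of $j$. Their exact inverses are polynomially bounded in $j$ on Sobolev spaces, with a fixed loss of derivatives, by Lemma 4.3 and Proposition 3.1(2). Thus, to leading order, the exact inverses act on amplitudes as division by $k\omega$ and by $(2-2^\alpha)\omega$.

In particular,
$$
w^*:=(D_\nu+\mu)^{-1}K^{[j]}w=j^{-1}e^{\mathrm iS}(1+o(1)).
$$
By (4.3), $(j+D_{\mathbf j})w^*=w$. Since $K^{[j]}$ is self-adjoint, $w^*$ lies in the kernel of the adjoint of $L^{[j]}+\mu$. Also $\langle\overline{w^*}w\rangle=j^{-1}(1+o(1))$.

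**Step 4: the first two orders.** Let $H=P(v+\beta)$, where $v=\sum v_kE^k$ is real-valued and $\beta=\sum\beta_kE^k$ is imaginary-valued. Assume that the sums are finite, that $k\ne0$, and that the amplitudes are $O(1)$. Then
$$
Q:=\frac{q_H}{q_Z}=\sum_kE^k\big(f^0_k+f^1_k\,\mathsf D_k\big),\qquad f_k^0,f_k^1=O(1),\qquad f^1_k|_{\eta=0}=v_k+\beta_k .
$$
Since $\overline{\mathsf D_k}=-e^{\mathrm i\eta}\mathsf D_{-k}$, the functions $\operatorname{Re}Q$ and $\mathrm i\operatorname{Im}Q$ have the same form. Their leading amplitudes $f^1_k|_{\eta=0}$ are $\beta_k$ and $v_k$ respectively. Further,
$$
\Lambda H=P\sum_kkj(v_k+\beta_k)E^k+o(j).
$$
Replacing $Z$ by $Z+H$ multiplies $g$ by $|1+Q|^{-\alpha}$. Up to cubic terms,
$$
|1+Q|^{-\alpha}=1-\alpha\operatorname{Re}Q+\frac\alpha2(\mathrm i\operatorname{Im}Q)^2+\frac{\alpha(\alpha+1)}2(\operatorname{Re}Q)^2. \tag{4.6}
$$

Take $\beta=0$. By (4.5),
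$$
d\mathcal N[H]/P=\kappa aj^\alpha\sum_kk|k|^{\alpha-1}v_kE^k+o(j^\alpha),
$$
and the main term is imaginary-valued. So is $D_{\nu^0}v$. Hence $G=o(j^\alpha)$ on such functions. Step 3 now shows that $Z_1$ has amplitudes
$$
v_{\pm1}=J+o(1),\qquad \beta_{\pm1}=o(1).
$$

Let $Z_2$ be the coefficient of $\varepsilon^2$ in $Z(y)$. The forcing term in its equation is the coefficient $\mathcal N_2$ of $\varepsilon^2$ in $\mathcal N(Z+\varepsilon Z_1)$. By (4.5), $\mathcal N_2=O(j^{1+\alpha})$. Only the term $\frac\alpha2(\mathrm i\operatorname{Im}Q)^2$ of (4.6) contributes at that order. So the main part of $\mathcal N_2/P$ is real-valued, and its amplitude along $E^2$ is
$$
\frac\alpha2aJ^2j^{1+\alpha}\big(I(2)-2I(1)\big)=\kappa aJ^2j^{1+\alpha}\,\frac{2^\alpha-1}{1+\alpha}.
$$
By (2.2) and Step 3, the harmonics $\pm2$ of $Z_2$ have amplitudes $v_{\pm2}=O(j)$ and
$$
\beta_2=jJ^2\,\frac{2^\alpha-1}{2(1+\alpha)}+o(j). \tag{4.7}
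$$

Next, $\Lambda Z_1/P=jJ(E-E^{-1})+o(j)$. The coefficient of $\varepsilon^2$ in $\langle a(Z+\varepsilon Z_1)\rangle$ is therefore $-\alpha j^2\langle aJ^2\rangle+o(j^2)$. By (G4) and the normalization $\langle a\rangle=1$, the harmonic $0$ of $Z_2$ satisfies
$$
Z_{2,0}=O(j^2),\qquad \langle da[Z_{2,0}]\rangle=\alpha j^2\langle aJ^2\rangle+o(j^2). \tag{4.8}
$$

**Step 5: the frequency shift.** By Lemma 2.1, the formal operator $L(y)$ annihilates $(P(y)^\vee D_\vartheta Z(y))^{\rm od}$. At $\zeta=0$, write this series as $\varepsilon\rho_1+\varepsilon^2\rho_2+\cdots$, and write $K(y)=K+\varepsilon K_1+\varepsilon^2K_2+\cdots$. Take the harmonic $1$ of the terms of order $\varepsilon^3$, and pair it with $w^*$. This gives
$$
T\,\langle\overline{w^*}w\rangle=\big\langle\bar w\,[K_1\rho_2+K_2\rho_1]_1\big\rangle, \tag{4.9}
$$
where $[\cdot]_1$ is the coefficient of $e^{\mathrm i\vartheta}$.

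The amplitudes of $\rho_2$ are $O(j)$, since $D_\vartheta$ kills $Z_{2,0}$. The kernel of $K_1$ involves only $\operatorname{Re}Q$ for $H=Z_1$, whose leading amplitudes are $o(1)$. Hence $K_1\rho_2=o(j^{1+\alpha})$.

We have $\rho_1=E-E^{-1}+o(1)$. Up to $o(j^{1+\alpha})$, the amplitude of $K_2\rho_1$ along $E$ is the sum of three terms.

- The square $\frac\alpha2(\mathrm i\operatorname{Im}Q)^2$ for $H=Z_1$ gives
$$
\frac{\alpha aJ^2j^{1+\alpha}}{4\pi}\int_{\mathbb R}\frac{(e^{\mathrm ix}-1)^2e^{-\mathrm ix}-2|e^{\mathrm ix}-1|^2e^{\mathrm ix}}{|x|^{2+\alpha}}\,dx
=-\kappa aJ^2j^{1+\alpha}\,\frac{2^{1+\alpha}-1}{1+\alpha}.
$$
- The term $-\alpha\operatorname{Re}Q$ for the harmonic $2$ of $Z_2$ gives, by (4.7),
$$
\frac{\alpha a\beta_2j^\alpha}{2\pi}\int_{\mathbb R}\frac{2\sin x}{x|x|^\alpha}\,dx=\kappa aJ^2j^{1+\alpha}\,\frac{2^\alpha-1}{1+\alpha}.
$$
- The harmonic $0$ of $Z_2$ gives $\kappa j^{\alpha-1}da[Z_{2,0}]$.

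Adding these terms and using (4.8) and (4.9) proves the formula for $T$.

At order $\zeta_i\varepsilon$, the same pairing gives
$$
\partial_{\zeta_i}\nu_*(0)\,\langle\overline{w^*}w\rangle=\big\langle\bar w\,(\partial_{\zeta_i}K)w\big\rangle-\big\langle\overline{w^*}\,(-\mathrm i\partial_{\varphi_i})w\big\rangle .
$$
The function $\partial_{\zeta_i}Z(0)$ does not depend on $j$. Up to $o(j^{\alpha-1})$, the right-hand side is therefore $\kappa j^{\alpha-1}\langle\partial_{\zeta_i}a\rangle-j^{-1}\langle\partial_{\varphi_i}S\rangle$. Both averages vanish. ∎

## 5. Nash–Moser scheme

Fix $j$ large. From now on, $\mathbf j$ denotes the enlarged wave vector, and $l=(l',k)\in\mathbb Z^{d+1}$.

For reduction data with frequency $\nu$, let $\mathsf R(l)$ be the supremum of the norms of the inverses of the maps
$$
\nu\cdot l,\qquad \nu\cdot l-A_{\mathbf j\cdot l},\qquad X\mapsto(\nu\cdot l)X-A_{n+\mathbf j\cdot l}X+XA_n\quad(n\in\mathbb Z).
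$$
Let $\mathsf r$ be the square of the largest size of a block. If $\Delta=\operatorname{dist}(\nu\cdot l,\Sigma_{\mathbf j\cdot l})$, then Cramer's rule gives
$$
\Delta^{-1}\le C\,\mathsf R(l),\qquad \mathsf R(l)\le C(1+\Delta^{-\mathsf r}). \tag{5.1}
$$
By (3.1), a change of size $\epsilon$ in $(\nu,\Omega,A')$ changes all these maps by $O(\epsilon|l|)$, uniformly in $n$.

### 5.1. Removal of the resonances

**Lemma 5.1.** *Regard $Z$ as a function on $\mathbb T^{d+1}$ with frequency $\nu^0$. It has reduction data with vanishing errors such that $\mathsf R(l)$ is finite and polynomially bounded for all $l\ne0$.*

*Proof.* Start with the data of (G2). If $|l'|\ge L_0(1+|k|j^{\alpha'})$, then (G3) bounds $\Delta$ from below. Otherwise $\Delta\ge1$ for large $|k|$, by (4.2). So only finitely many $l\neq0$ are exceptional. For each of them $\nu^0\cdot l\ne0$. By (4.2) again, $\nu^0\cdot l$ is a difference of eigenvalues of $A_{n+\mathbf j\cdot l}$ and $A_n$ for only finitely many $n$.

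In each of the finitely many non-scalar blocks, choose a basis adapted to the generalized eigenspaces. Every index $n$ then has a pair $(p(n),\lambda(n))$, where $\lambda(n)$ is its eigenvalue. Add an auxiliary index $*$ with pair $(0,0)$. Call two indices equivalent if their pairs differ by $(\mathbf j\cdot l,\nu^0\cdot l)$ for some $l$. Only finitely many indices are equivalent to another one.

Choose a representative in each class, taking $*$ in its own class. Let $\ell(n)$ be the unique vector such that the pair of $n$ minus the pair of its representative is $(\mathbf j\cdot\ell(n),\nu^0\cdot\ell(n))$. Make the replacements
$$
\Phi\to\Phi\operatorname{diag}(e^{\mathrm i\ell(n)\cdot\varphi}),\qquad p\to p-\mathbf j\cdot\ell,\qquad A\to A-\operatorname{diag}(\nu^0\cdot\ell(n)).
$$
These are again reduction data with vanishing errors. Equivalent indices now have equal pairs, so no resonance with $l\ne0$ remains. The new divisors are old ones with $l$ shifted by a bounded amount. The polynomial bound for large $l$ therefore persists. For each of the remaining $l\neq0$, (4.2) gives $\Delta>0$. ∎

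This fixes $p$ and $\mathsf r$.

### 5.2. Initial approximation

The formal solution of Lemma 4.4 can be completed by formal reduction data. Since $\nu^0$ is Diophantine and $\langle a\rangle=1$, the equations $e_i=0$ determine $b_i(y)$ and $\Omega_i(y)$ in turn.

The equation $Y=0$ is solved order by order. At each order, the part of $Y$ with $l=0$ is added to $A$. The rest is removed by multiplying $\Phi$ by $1+\Psi$, where $(D_{\nu^0}\Psi)-[A(0),\Psi]$ equals that rest. Lemma 5.1 solves this equation with an arbitrarily small loss of width.

Truncate all these series at a large order $\mathtt N$. From now on, $\nu(y)$ is the resulting polynomial, and it will not be modified. Put
$$
\mathcal O=\{|\zeta|_\infty\le\varepsilon_0,\ \varepsilon_0\le\varepsilon\le2\varepsilon_0\}.
$$
On the complex $\varepsilon_0/2$-neighborhood of $\mathcal O$, the errors $\mathcal F,e_i,Y$ are $O(\varepsilon_0^{\mathtt N})$ in any fixed width below $s$. Since $\nu_*$ is even in $\varepsilon$,
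$$
\varepsilon\,\partial_\varepsilon\nu_*=2T\varepsilon^2(1+O(\varepsilon_0)). \tag{5.2}
$$

Let $(f_\iota)$ be the finite family formed by
$$
\big(PJ(V\mathbf v_n)^{\rm od},0\big)\quad(n\in p^{-1}(0)),\qquad (P,0),\qquad (0,1).
$$
We claim that there are holomorphic approximate preimages:
$$
(H_\iota,c_\iota)=O(\varepsilon_0^{-2}),\qquad d\mathcal F[H_\iota,c_\iota]-f_\iota=O(\varepsilon_0^{\mathtt N-3}). \tag{5.3}
$$
Indeed, the operator
$$
(H,\hat c,t)\mapsto d\mathcal F[H,\hat c]+t\,(\varepsilon^{-1}D_\vartheta Z(y),0)
$$
is a formal series with constant term $\mathcal D_0$. So it has a formal right inverse. Differentiating $\mathcal F=0$ in $\varepsilon$ gives
$$
d\mathcal F[\partial_\varepsilon Z,\partial_\varepsilon c]=-\varepsilon\partial_\varepsilon\nu_*\,(\varepsilon^{-1}D_\vartheta Z,0).
$$
By (5.2), this identity eliminates $t$ at the cost of a factor $\varepsilon_0^{-2}$. This proves (5.3).

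### 5.3. Iteration

Let $\gamma_*=\varepsilon_0^{\mathtt N_0}$. The exponents $\tau_*$ and $\mathtt N_0\ge2$ will be fixed in Section 5.4, in terms of $\alpha,d,\mathsf r$ only. Next we choose $\mathtt N$, and finally $\varepsilon_0$. Constants $C$ are independent of $\varepsilon_0$ and of the step $m$.

Put $\mathfrak d_m=\mathfrak d_0(m+1)^{-2}$ and $s_{m+1}=s_m-(2i_0+12)\mathfrak d_m$. Choose $s_0$ and $\mathfrak d_0$ so that $s_0+\mathfrak d_0<s$ and $s_\infty=\lim s_m>s^+$. Set
$$
\mathcal E_m=\varepsilon_0^{(\mathtt N-4)(3/2)^m},\qquad N_m=\mathfrak d_m^{-1}\log\mathcal E_m^{-1},\qquad r_0=\gamma_*,\qquad r_{m+1}=\gamma_*N_m^{-\tau_*-2}.
$$
The letter $\Gamma_m$ denotes any quantity bounded by
$$
\exp\big(C\mathfrak d_m^{-1/(1-\alpha)}\big)\,(N_m/\gamma_*)^{C_*},
$$
with $C_*$ independent of $\mathtt N$. For $\mathtt N$ large and then $\varepsilon_0$ small, we have $\Gamma_m\le\mathcal E_m^{-1/10}$ for all $m$.

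**Proposition 5.2.** *There are compact sets $\mathcal O=\mathcal O_0\supset\mathcal O_1\supset\cdots$ and data $(Z,c,b,\Omega,\Phi,A')_m$, holomorphic on the complex $r_m$-neighborhood of $\mathcal O_m$, with the following properties.*

1. *The first four components are real for real $y$.*
2. *The errors $\mathcal F,e_i,Y$ are at most $\mathcal E_m$ in width $s_m$.*
3. *The data of step $m+1$ differ from those of step $m$ by at most $\mathcal E_m^{3/4}$ in width $s_{m+1}+\mathfrak d_{m+1}$. For $Z$ we use the norm $\|\cdot\|'$.*
4. *$\mathcal O_{m+1}=\{y\in\mathcal O_m:\ \mathsf R_m(l)\le\gamma_*^{-1}|l|^{\tau_*}\text{ for }0<|l|\le N_m\}$.*

*Proof.* Section 5.2 provides step $0$. Assume that step $m$ is done. By 3 and Cauchy's inequality, the data and their first derivatives in $y$ are uniformly bounded on the $r_m/2$-neighborhood of $\mathcal O_m$. So the bounds in 4 hold, up to a factor $2$, on the $r_{m+1}$-neighborhood of $\mathcal O_{m+1}$. We work there and drop the index $m$. Each operation below loses $\mathfrak d$ in width, and truncation at $|l|\le N$ produces a factor $e^{-\mathfrak dN}=\mathcal E$.

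*Approximate inverse.* Let $\mathbf f=(f,t)$ be given. Write $f=P(Jf_1+f_2)$, with $f_1$ odd and $f_2$ even. Write also $V^{-1}f_1=\sum u_le^{\mathrm il\cdot\varphi}$, where $u_l$ is supported on $p^{-1}(\mathbf j\cdot l)$. Define
$$
\rho=\Big(V\sum_{0<|l|\le N}(\nu\cdot l-A_{\mathbf j\cdot l})^{-1}u_le^{\mathrm il\cdot\varphi}\Big)^{\rm ev},\qquad
\beta=\sum_{0<|l|\le N}\frac{(f_2-G\rho)_l}{\nu\cdot l}\,e^{\mathrm il\cdot\varphi},
$$
and $\mathcal P\mathbf f=P(J\rho+\beta)$. By (2.2) and (4.1),
$$
d\mathcal F[\mathcal P\mathbf f,0]=\mathbf f-\sum_\iota\ell_\iota(\mathbf f)f_\iota+O(\Gamma\mathcal E\|\mathbf f\|). \tag{5.4}
$$
Here the $f_\iota$ are formed with the current data. The numbers $\ell_\iota(\mathbf f)$ are the components of $u_0$, the average $\langle f_2-G\rho\rangle$, and $t-\langle da[\mathcal P\mathbf f]\rangle$. Estimating them with a fixed loss of width gives
$$
|\ell_\iota(\mathbf f)|\le C\gamma_*^{-2}\|\mathbf f\|_{s^+},
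$$
uniformly in $m$.

Let $\hat f_\iota=d\mathcal F[H_\iota,c_\iota]-f_\iota$, where $(H_\iota,c_\iota)$ are the fixed functions of (5.3) and the other data are the current ones. By (5.3), property 3 and Proposition 3.1, we have $\|\hat f_\iota\|_{s_m}\le\mathcal E_0^{1/2}$. Hence the matrix $(\ell_\iota(\hat f_{\iota'}))$ is small, and the operator $1+\sum\hat f_\iota\ell_\iota$ is invertible. Put
$$
\mathbf g=\Big(1+\sum_\iota\hat f_\iota\ell_\iota\Big)^{-1}\mathbf f,\qquad (H,\hat c)=(\mathcal P\mathbf g,0)+\sum_\iota\ell_\iota(\mathbf g)(H_\iota,c_\iota). \tag{5.5}
$$
By (5.4), $d\mathcal F[H,\hat c]=\mathbf f+O(\Gamma\mathcal E\|\mathbf f\|)$, and $(H,\hat c)=O(\Gamma\|\mathbf f\|)$.

*Correction of the solution.* Apply (5.5) to $\mathbf f=-\mathcal F$. Replace each Fourier coefficient $H_l(y)$ by $\frac12\big(H_l(y)+\overline{H_l(\bar y)}\big)$, and do the same for $\hat c$. This preserves the estimates, since $\mathcal F$ is real for real $y$. Add $(H,\hat c)$ to $(Z,c)$. The correction is $O(\Gamma\mathcal E)$, and the new value of $\mathcal F$ is $O(\Gamma\mathcal E^2)$.

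*Correction of the flow.* The errors $e_i$ are now $O(\Gamma\mathcal E)$. For $i=1,\dots,i_0$ in turn, add
$$
\sum_{0<|l|\le N}(\nu\cdot l)^{-1}(e_i)_le^{\mathrm il\cdot\varphi}
$$
to $b_i$. For $i\ge2$, also set $\Omega_i=\langle\Pi_i\rangle$. Since $\Pi_i$ depends only on the preceding $b$'s, all the $e_i$ become $O(\Gamma\mathcal E^2)$. For the average of $e_1$, this uses $\langle e_1\rangle=\kappa(\langle a\rangle-1)$.

*Correction of the reduction.* These changes modify $R$, $\Omega$ and $Y$ by $O(\Gamma\mathcal E)$, by Proposition 3.1 and (3.1). The bounds on $\mathsf R(l)$ persist up to another factor $2$. Let $\langle Y\rangle$ be the part of $Y$ with $l=0$, which is block diagonal. Let $Y^>$ be the part with $|l|>N$. Solve
$$
(D_\nu\Psi)-[A,\Psi]=Y-\langle Y\rangle-Y^>
$$
with $\Psi=O(\Gamma\mathcal E)$. Replace $\Phi$ by $\Phi(1+\Psi)$ and $A$ by $A+\langle Y\rangle$. The new error is
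$$
(1+\Psi)^{-1}\big(Y^>+Y\Psi-\Psi\langle Y\rangle\big)=O(\Gamma\mathcal E^2).
$$
Since $\Gamma\le\mathcal E^{-1/10}$, step $m+1$ is complete. ∎

### 5.4. Final Cantor set estimates

Choose smooth cutoffs $\chi_m$ equal to $1$ on $\mathcal O_{m+1}$, supported within distance $r_{m+1}/2$ of it, and with $C^{\mathsf r}$ norm $O(r_{m+1}^{-\mathsf r})$. Put
$$
\tilde A'=A'_0+\sum_m\chi_m\,(A'_{m+1}-A'_m),
$$
and define $\tilde\Omega$ in the same way. By Cauchy's inequality, these functions are bounded in $C^{\mathsf r}(\mathcal O)$, uniformly in $\varepsilon_0$. Let $\tilde{\mathsf R}$ be formed with them, and set
$$
\mathcal O_\infty=\big\{y\in\mathcal O:\ \tilde{\mathsf R}(l)\le\tfrac12\gamma_*^{-1}|l|^{\tau_*}\text{ for all }l\ne0\big\}.
$$
On $\mathcal O_m$, the extended data differ from those of step $m$ by $O(\mathcal E_m^{3/4})$. By induction, $\mathcal O_\infty\subset\mathcal O_m$ for every $m$.

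**Lemma 5.3.** *Let $\Omega(t)$ and $A'(t)$ be bounded in $C^{\mathsf r}$ on a bounded interval, with $\Omega$ real and $\Omega_1=\kappa$. Let $x(t)$ be real, with $|x'|\ge\Lambda_0$ and $\|x'\|_{C^{\mathsf r-1}}\le C\Lambda_0$. There is $C_1$ such that, if $\Lambda_0\ge C_1\langle q\rangle^{\alpha'}$ and $0<\epsilon<1$,*
$$
\big|\{t:\operatorname{dist}(x(t),\Sigma_q(t))<\epsilon\}\big|\le C\langle q\rangle^{1/\delta}\epsilon^{\delta/(2\mathsf r)} .
$$

*Proof.* For fixed $n$, the set $\operatorname{spec}A_{n+q}-\operatorname{spec}A_n$ equals $\Omega(n+q)-\Omega(n)+\operatorname{spec}\mathsf B$. Here $\mathsf B$ is a matrix of size $r'\le\mathsf r$, bounded in $C^{\mathsf r}$. Put $x_n=x-\Omega(n+q)+\Omega(n)$. Since $\Omega_1$ is constant, (3.1) gives $|x_n'|\ge\Lambda_0/2$.

The points to be excluded lie in an interval where $|x_n|\le C$, and they satisfy $|\det(x_n-\mathsf B)|\le C\epsilon$. On that interval,
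$$
\partial_t^{r'}\det(x_n-\mathsf B)=r'!\,(x_n')^{r'}+O(\Lambda_0^{r'-1}).
$$
For large $C_1$, the real part has modulus at least $1$. Recall the classical fact that a real function with $|f^{(r')}|\ge1$ on an interval satisfies $|\{|f|\le\epsilon\}|\le C\epsilon^{1/r'}$. So the index $n$ excludes measure $O(\epsilon^{1/\mathsf r})$. The same argument applies to $\operatorname{spec}A_q$ and to $0$.

For $|n|\ge C\langle q\rangle^{1/\delta}\epsilon^{-1/(2\mathsf r)}$, all the differences are $O(\epsilon^{\delta/(2\mathsf r)})$ by (4.2). Together, these $n$ exclude only points where $|x|\le C\epsilon^{\delta/(2\mathsf r)}$. Summing over the other $n$ gives the result. ∎

*Proof of Proposition 4.2.* We first estimate $|\mathcal O\setminus\mathcal O_\infty|$.

Let $L_1$ be large and independent of $\varepsilon_0$. For $0<|l|<L_1$, Lemma 5.1 and continuity give $\tilde{\mathsf R}(l)\le C$ on $\mathcal O$. These $l$ exclude nothing.

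Let $|l|\ge L_1$. By (4.2), nothing is excluded unless $|\nu(y)\cdot l|\le C|l|^\alpha$ somewhere in $\mathcal O$. For $L_1$ large, this forces
$$
|k|\mu\le C_2|l'|_\infty,
$$
where $C_2$ depends on the old torus but not on $j$. Choose $i$ with $|l'_i|=|l'|_\infty$. By Proposition 4.5, $C_2|\nabla_\zeta\nu_*|\le\mu/2$ on $\mathcal O$, provided $j$ is large and $\varepsilon_0$ is small. Hence
$$
|\partial_{\zeta_i}(\nu(y)\cdot l)|\ge\tfrac12|l'|_\infty\ge|l|/C .
$$
Apply Lemma 5.3 on the lines in this direction, and use (5.1) and Fubini's theorem. For $\tau_*$ large we obtain
$$
|\mathcal O\setminus\mathcal O_\infty|\le C\sum_{l\neq0}|l|^{1/\delta}\big(\gamma_*|l|^{-\tau_*}\big)^{\delta/(2\mathsf r^2)}\le C\gamma_*^{\delta/(2\mathsf r^2)} .
$$
Choose $\mathtt N_0$ so that the right-hand side is $O(\varepsilon_0^{d+2})$. Since $|\mathcal O|$ is of order $\varepsilon_0^{d+1}$, the set $\mathcal O_\infty$ has positive measure.

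For $y\in\mathcal O_\infty$, the data converge in width $s_\infty$ and the errors vanish in the limit. This gives (G1), (G2) and the closeness to the old torus. The harmonics $\pm1$ of $Z^+$ equal $\varepsilon Z_1+O(\varepsilon_0^2)$, so they do not both vanish.

For (G4), repeat the construction (5.5) with the limiting data and $N=\infty$. There is now no error term in (5.4), and the matrix $(\ell_\iota(\hat f_{\iota'}))$ is still small. So (5.5) defines an exact right inverse. It is continuous on $\mathcal X_{s^+}$ and on $C^\infty$, by the two parts of Proposition 3.1 and the polynomial bounds on the divisors. Its real part is again a right inverse.

It remains to obtain (G3). By (5.2), the map $y\mapsto\nu(y)$ is a diffeomorphism on $\mathcal O$. Fix $\varepsilon_0$ and use $\nu^+$ as the parameter, on balls contained in $\nu(\mathcal O)$. The extended data are bounded in $C^{\mathsf r}$ in this parameter.

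Let $\tilde\mu_{j'}$ be the extended scalar blocks. Since $\Omega_1$ is constant, their derivatives are $O(j'^{\,\alpha'})$. Suppose that $j'\ge L_0$ and $|l|\ge L_0(1+|k'|j'^{\,\alpha'})$, with a new large constant $L_0$. Then Lemma 5.3 applies, along a coordinate direction in which $l$ is largest, to
$$
x=\nu^+\cdot l+k'\operatorname{Re}\tilde\mu_{j'},\qquad q=\mathbf j\cdot l+k'j' .
$$
Take $\epsilon=\gamma(|l|+|k'|j')^{-\tau}$ with $\tau$ large, and sum over $(l,k',j')$. For $k'=0$ the condition does not depend on $j'$ and is counted once. The total excluded measure tends to $0$ with $\gamma$. On $\mathcal O_\infty$, the numbers $\tilde\mu_{j'}$ are the real eigenvalues $\mu_{j'}$, and $\nu^+$ is Diophantine. Thus (G3) holds for almost every $\nu^+\in\nu(\mathcal O_\infty)$. ∎

## 6. Proof of the main results

Start from the Rankine vortex, and choose decreasing widths that stay larger than $s$. Apply Proposition 4.2 repeatedly, with increasing $j_d\in\mathbb J$ so large that $0<\mu_{j_d}<j_d$. This gives good tori $(Z^{(d)},c^{(d)},\nu^{(d)})$. For each $d$ there is $l^{(d)}\in\mathbb Z^d$, with last component $\pm1$, such that $Z^{(d)}_{l^{(d)}}\ne0$.

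At each step, take $\varepsilon_0$ so small that the increments in $\|\cdot\|'_s$ have sum at most $\epsilon$, and that $c^{(d)}$ and each component of $\nu^{(d)}$ converge. We also require that the following finitely many conditions, valid at step $d$, survive in all later steps and in the limit:

- $0<\nu_n<j_n$ for $n\le d$;
- $Z_{l^{(d)}}\ne0$;
- $\nu\cdot l\ne0$ for all $l\in\mathbb Z^d$ with $0<|l|_\infty\le d$.

The limit $(Z,c,\nu)$ satisfies the estimate of Theorem 1.1, and $\nu$ is rationally independent. Since $|\nu\cdot l|\le|l|$, the function $z_\varphi$ is analytic in $(t,\sigma)$. The corresponding finite-dimensional solutions converge to it in $C^1$, locally in time, with a uniform chord-arc bound. We may therefore pass to the limit in (2.1). This proves assertion 1.

The identity in assertion 2 follows from the change of parameter $\sigma\mapsto\sigma-ct$. The map $\varphi\mapsto\partial D_\varphi(0)$ is continuous on a compact space, so it suffices to prove that it is injective.

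Suppose that $D_\varphi(0)=D_{\varphi'}(0)$. Then $z_\varphi(0,\sigma)=z_{\varphi'}(0,f(\sigma))$ for an orientation preserving analytic diffeomorphism $f$. Both $z_\varphi(t,\sigma)$ and $z_{\varphi'}(t,f(\sigma))$ solve (2.1), which determines all their time derivatives at $t=0$. By analyticity they coincide for all $t$.

The numbers $c+\nu\cdot l$ are distinct, so we may compare the coefficients of $e^{\mathrm i(c+\nu\cdot l)t}$. The coefficient with $l=0$ gives $f=\mathrm{id}$. The coefficients with $l=l^{(d)}$ then give $l^{(d)}\cdot(\varphi-\varphi')\in2\pi\mathbb Z$ for all $d$. By induction on $d$, we get $\varphi=\varphi'$. This proves assertion 2. The same argument applies to each finite-dimensional family given by Proposition 4.2, which proves Theorem 1.2.

Finally, in a frame rotating with angular velocity $c_0$, the motion on $\mathbb T^{\mathbb N}$ is linear with frequency $\omega=\nu-(c-c_0)\mathbf j$. Since $\nu$ is rationally independent, the map $l\mapsto\mathbf j\cdot l$ is injective on the group $\{l:\omega\cdot l=0\}$. This group is therefore trivial or generated by one primitive vector. In both cases, the quotient of $\mathbb Z^{(\mathbb N)}$ by it is free of infinite rank.

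By duality, the closure of $\{\omega t:t\in\mathbb R\}$ is isomorphic to $\mathbb T^{\mathbb N}$, and the flow on it has rationally independent frequencies. The frequency module of a quasi-periodic motion has finite rank, so this motion is not quasi-periodic. This proves assertion 3 and completes the proof of Theorem 1.1. ∎
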